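\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\eps}{\varepsilon}

\title{Universal graphs for graphs of bounded density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A graph has density at most $d$ if every vertex set $U$ spans at most $d|U|$ edges.
We prove that for every rational $d>1$ there is a graph with exactly $n$ vertices and $O(n^{2-1/d})$ edges
that contains every $n$-vertex graph of density at most $d$. The number of edges is optimal up to a constant factor.
This proves a conjecture of Alon, Dodson, Jackson, McCarty, Nenadov, and Southern, and determines the
order of magnitude in a question of Alon on degenerate graphs.
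For $r$-uniform hypergraphs we obtain the optimal bound $O(n^{r-1/d})$ for every rational $d>1/(r-1)$.
\end{abstract}

\section{Introduction} \label{sec:intro}

A recurring task in combinatorics is to find one small object that contains every member of a large family.
A graph $G$ is {\em universal} for a family $\mathcal F$ if each member of $\mathcal F$ is a subgraph of $G$,
not necessarily induced. The basic extremal question asks how few edges such a graph can have.
It has been studied for more than forty years, partly because of its uses in the design of circuits and of
parallel architectures (see \cite{BCLR}).

For $n$-vertex trees, Chung and Graham \cite{ChGr} showed that the answer has order $n\log n$.
For $n$-vertex graphs of maximum degree $\Delta\ge3$, a counting argument gives the lower bound $\Omega(n^{2-2/\Delta})$.
Following work of Alon, Capalbo, Kohayakawa, R\"odl, Ruci\'nski, and Szemer\'edi \cite{ACKRRS},
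Alon and Capalbo came within a polylogarithmic factor of this bound with a host on exactly $n$ vertices \cite{AlCa07},
and then matched it with a host on $O(n)$ vertices \cite{AlCa08}.

Less is known when large degrees are allowed. A graph is {\em $D$-degenerate} if its vertices can be ordered so that
each has at most $D$ earlier neighbors. Alon asked how many edges are needed for a graph to be universal for
the $D$-degenerate graphs on $n$ vertices. Allen, B\"ottcher, and Liebenau \cite{AlBoLi} proved that the answer lies between
$\Omega(n^{2-1/D})$ and $O(n^{2-1/D}(\log n)^{2/D}(\log\log n)^5)$.

Alon, Dodson, Jackson, McCarty, Nenadov, and Southern \cite{ADJMNS} proposed a common explanation for these exponents.
Say that a graph or hypergraph has {\em density at most $d$} if every set $U$ of vertices spans at most $d|U|$ edges.
Graphs of maximum degree $\Delta$ have density at most $\Delta/2$, and $D$-degenerate graphs have density at most $D$.

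\begin{conj}[\cite{ADJMNS}] \label{conj:density}
For every rational $d>1$, there is a graph with $O(n^{2-1/d})$ edges that is universal for the $n$-vertex graphs of density at most $d$.
\end{conj}

They constructed a universal graph with $O(n^{2-1/(\lceil d\rceil+1)})$ edges. For target graphs that in addition have bounded
maximum degree, they obtained $n^{2-1/d+o(1)}$ edges, and $O(n^{2-1/d})$ edges when $d$ is an integer.

The same questions have been studied for $r$-uniform hypergraphs, or {\em $r$-graphs}. For maximum degree $\Delta$,
Hetterich, Parczyk, and Person \cite{HePaPe} attained the counting bound $n^{r-r/\Delta}$ up to a constant factor when $r$ is even,
$r$ divides $\Delta$, or $\Delta=2$. Nenadov \cite{Nenadov} came within a polylogarithmic factor of it in general.
For $D$-degenerate $r$-graphs, Allen, B\"ottcher, and Katz \cite{AlBoKa} came within a polylogarithmic factor of $n^{r-1/D}$.
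These are the best bounds known to us.

\medskip

We prove Conjecture~\ref{conj:density} in every uniformity, with a host that has no spare vertices.

\begin{thm} \label{thm:main}
Let $r\ge2$ be an integer and let $d>\frac1{r-1}$ be rational. There is a constant $C$ such that for every $n$,
some $r$-graph with exactly $n$ vertices and at most $Cn^{r-1/d}$ edges is universal for the
$r$-graphs of density at most $d$ on at most $n$ vertices.
\end{thm}

The number of edges is optimal up to the value of $C$, as we check in Section~\ref{sec:lower}.
The range of $d$ is also optimal. Indeed, a star with $q$ edges, any two of which meet only in the center, has density
at most $\frac1{r-1}$ and at most $rq$ vertices. A universal $r$-graph for this density therefore contains $j$ disjoint stars with
$\lfloor n/(rj)\rfloor$ edges each, for every $j\le n/r$. Its $j$-th largest degree is at least $\lfloor n/(rj)\rfloor$,
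so it has $\Omega(n\log n)$ edges, whereas $n^{r-1/d}=n$.

An $r$-graph is $D$-degenerate if its vertices can be ordered so that each is the last vertex of at most $D$ edges.
Taking $d=D$ in Theorem~\ref{thm:main} removes the logarithmic factors from the bounds of \cite{AlBoLi} and \cite{AlBoKa}.

\begin{thm} \label{thm:degenerate}
Let $r\ge2$ and $D\ge1$ be integers with $(r,D)\ne(2,1)$. The least number of edges in an $r$-graph universal for the
$D$-degenerate $r$-graphs on $n$ vertices is $\Theta(n^{r-1/D})$. This order is attained on exactly $n$ vertices.
\end{thm}

Taking $d=\Delta/r$ does the same for the bound of \cite{Nenadov}. As far as we know, the last sentence of
the next theorem is new even for graphs.

\begin{thm} \label{thm:bounded}
Let $r,\Delta\ge2$ be integers with $(r,\Delta)\ne(2,2)$. The least number of edges in an $r$-graph universal for the
$r$-graphs on $n$ vertices with maximum degree at most $\Delta$ is $\Theta(n^{r-r/\Delta})$. This order is attained on exactly $n$ vertices.
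\end{thm}

Our accounting resembles that in Lee's proof \cite{Lee} of the Burr--Erd\H{o}s conjecture on Ramsey numbers of degenerate graphs
(see \cite{ChLi} for a recent development). Lee allowed exceptional objects, assigned each a numerical {\em defect},
and bounded a high moment of the defect. He also cut the target graph into layers whose sizes decay geometrically, and gave them
parts of the host whose sizes decay at a slower geometric rate. This accounting made a nearly linear bound linear.
Ours concerns the design of a host graph. Our defect is attached to a vertex of the target, and measures how imprecisely the position of
that vertex is prescribed. We bound one moment of the defect, while the number of edges of the host depends only on a lower moment.
We do not use dependent random choice, the other ingredient of Lee's proof.

Several further ingredients come from earlier work on universality. Hosts built from products are due to Alon and Capalbo \cite{AlCa07, AlCa08}.
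The decomposition into graphs with at most one cycle in each component is used in \cite{ADJMNS}, and Lemma~\ref{lem:split} is a variant of the
hypergraph decomposition in \cite{Nenadov}. Cutting these graphs into pieces and distributing the pieces by the Beck--Fiala theorem
also comes from \cite{ADJMNS}, where the vertices removed in the cutting are joined to everything. Hierarchies of separators appear in
\cite{ChGr, BCLR}, and a host with layers of different degrees appears in \cite{AlBoLi}. The final matching step is in the spirit of the
concentrators of \cite{ACKRRS} and of Montgomery's robust matchings \cite{Montgomery}.

Section~\ref{sec:lower} contains the short proofs of the lower bounds. In Section~\ref{sec:prelim} we decompose the target, define the defect,
and outline the argument. Section~\ref{sec:embedding} assigns positions to the vertices of the target.
In Section~\ref{sec:proof} we build the host and prove Theorem~\ref{thm:main}, assuming a lemma on defects whose proof occupies
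Section~\ref{sec:defects}. Some remarks are collected in Section~\ref{sec:remarks}.

\medskip

\noindent \textbf{Notation}. We write $[m]=\{1,\dots,m\}$ and $x_+=\max\{x,0\}$. For a function $w$ on vertices and a set $U$,
we write $w(U)=\sum_{v\in U}w(v)$. Components and cycles of a directed graph are those of its underlying simple graph.
Implicit constants depend only on $r$ and $d$.

\section{Lower bounds} \label{sec:lower}

The lower bounds follow from a standard count (compare \cite{ACKRRS, AlBoLi, ADJMNS}), which we include for completeness.

\begin{lem} \label{lem:count}
Fix $r\ge2$, $d>\frac1{r-1}$ and $K\ge1$. Let $\mathcal F$ be a family of at least $(n^{(r-1)d}/K)^n$ $r$-graphs on the vertex set $[n]$,
each with at most $dn$ edges. If $n$ is large, then every $r$-graph universal for $\mathcal F$ has at least $c_0n^{r-1/d}$ edges,
where $c_0=c_0(d,K)>0$.
\end{lem}
\begin{proof}
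Let the universal $r$-graph have $M$ edges, and put $M'=\max\{M,dn\}$. A member of $\mathcal F$ is determined by the
edge set of one of its copies, together with the labels of the vertices covered by these edges. Hence
\[
(n^{(r-1)d}/K)^n\le n!\sum_{j\le dn}\binom Mj\le n^n\Big(\frac{3M'}{dn}\Big)^{dn}.
\]
This gives $M'\ge c_0n^{r-1/d}$. Since $r-1/d>1$, we have $M'=M$ for large $n$.
\end{proof}

\begin{prop} \label{prop:lower}
A universal $r$-graph for the family in Theorem~\ref{thm:main}, \ref{thm:degenerate} or \ref{thm:bounded}
has $\Omega(n^{r-1/d})$ edges for large $n$, where $d=D$ in the second case and $d=\Delta/r$ in the third.
\end{prop}
\begin{proof}
Choose an integer $p\ge r$ such that $dp$ is an integer. After setting aside fewer than $p$ isolated vertices, we may assume that $n=pt$.
Split $[n]$ into classes $U_1,\dots,U_p$ of size $t$. Cut a circle of length $p$ into arcs $I_1,\dots,I_p$ of length $1$, and also
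into arcs $J_1,\dots,J_{dp}$ of length $1/d<r-1$. Each $J_h$ overlaps at most $r$ of the arcs $I_i$.
Choose an $r$-set $R_h\subseteq[p]$ containing their indices.

For each $h$, take a matching of $t$ edges, each having one vertex in every $U_i$ with $i\in R_h$. Let $H$ be the union of these matchings.
Let every edge of the $h$-th matching send the charge $d|I_i\cap J_h|$ to its vertex in $U_i$. Each edge sends at least $1$ in total and
each vertex receives $d$, so $H$ has density at most $d$. There are $(t!)^{(r-1)dp}\ge(t/3)^{(r-1)dn}$ choices for the matchings.
Each $H$ arises from at most $(2^{dp})^{dn}$ of them, since it suffices to record which matchings contain each edge.
Thus Lemma~\ref{lem:count} applies. If $d=\Delta/r$ and we take $p=r$, then $H$ has maximum degree at most $\Delta$, which settles the third case too.

For the second case, choose for every sufficiently large $i\le n$ exactly $D$ edges with last vertex $i$. There are $\Omega(i^{(r-1)D})$ choices
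for each $i$, and so Lemma~\ref{lem:count} applies with $d=D$.
\end{proof}

Theorems~\ref{thm:degenerate} and \ref{thm:bounded} follow from Theorem~\ref{thm:main} and Proposition~\ref{prop:lower}.
The rest of the paper proves Theorem~\ref{thm:main}.

\section{Preliminaries} \label{sec:prelim}

We use two published results besides the theorems of Hall and K\"onig. The first is the vector form of the Beck--Fiala theorem.

\begin{thm}[\cite{BeFi}] \label{thm:BF}
If $u_1,\dots,u_t\in\mathbb R^N$ satisfy $\|u_h\|_1\le s$ for all $h$, then there are signs $\xi_h\in\{-1,1\}$ with
$\|\sum_h\xi_hu_h\|_\infty\le2s$.
\end{thm}

The second is the existence of cubic expanders (see, for example, \cite{Bollobas}).

\begin{thm} \label{thm:expander}
There is a constant $c\in(0,1)$ such that for every even $Q\ge4$, there is a $3$-regular graph on $Q$ vertices in which every set $S$
of at most $Q/2$ vertices sends at least $c|S|$ edges to its complement.
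\end{thm}

We now fix the parameters for the rest of the paper. Put $\eps=c/12$. Write $d=a/b$, where $a$ and $b$ are positive integers, not
necessarily coprime, and $a$ is so large that
\begin{equation} \label{eq:tau}
a\ge r\qquad\text{and}\qquad \tau:=2^{a-2/3}\ge\max\{2ar,\ 6/\eps\}.
\end{equation}
The assumption on $d$ gives
\begin{equation} \label{eq:b}
b<(r-1)a\le r(a-1).
\end{equation}
Put $L_0=2304\,a2^a/\eps$. For $n<2^aL_0$ the complete $r$-graph is a suitable host, so assume that $n\ge2^aL_0$. Choose the integer $k\ge1$ so that
\[
m=2^k,\qquad L=n/m^a,\qquad L_0\le L<2^aL_0.
\]
Finally, for $j\in[k]$ let $s_j=72a\cdot2^{j/3}\tau^j$.

Throughout, $H$ is an $r$-graph of density at most $d$. By adding isolated vertices, we assume that it has exactly $n$ vertices.

\subsection{Decomposing $H$}

In the following lemma a path may consist of a single vertex. The {\em tails} of a directed path are its vertices other than the last one.

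\begin{lem} \label{lem:split}
For every edge $e$ of $H$ there are directed paths $P_1(e),\dots,P_a(e)$, with all vertices in $e$, such that:
\begin{itemize}
\item[(i)] the paths $P_1(e),\dots,P_a(e)$ have $b$ arcs in total, counted with multiplicity;
\item[(ii)] for each $i\in[a]$, every vertex is a tail of $P_i(e)$ for at most one edge $e$;
\item[(iii)] the paths $P_1(e),\dots,P_a(e)$ do not all have the same last vertex.
\end{itemize}
\end{lem}
\begin{proof}
Give each edge $b$ tokens. Any set $E'$ of edges covers at least $b|E'|/a$ vertices. By Hall's theorem, we can hand each token to a
vertex of its edge so that no vertex receives more than $a$ tokens. Using \eqref{eq:b}, divide the tokens of each edge into $r-1$ bundles
of at most $a$ tokens. The tokens are the edges of a bipartite multigraph between bundles and vertices, with maximum degree at most $a$.
By K\"onig's theorem it has a proper edge coloring with colors from $[a]$.

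Let $T_i(e)$ be the set of vertices that receive a token of color $i$ from $e$. Then $|T_i(e)|\le r-1$ and $\sum_i|T_i(e)|=b$.
For fixed $i$, the sets $T_i(e)$ are pairwise disjoint. Let $P_i(e)$ pass through $T_i(e)$ in any order and end at some vertex of
$e\setminus T_i(e)$. This gives (i) and (ii). By the strict inequality in \eqref{eq:b}, some $i$ has $|T_i(e)|\le r-2$.
For this $i$ there are at least two choices of last vertex, so we can arrange (iii).
\end{proof}

Fix these paths. Let $F_i$ be the directed graph on $V(H)$ formed by the arcs of all the paths $P_i(e)$. It has maximum out-degree at most $1$,
so each of its connected subgraphs has at most one cycle. For distinct vertices $u,v$, write $v\to u$ if some edge $e$ contains $u$
and has $v$ as a tail of one of its paths. By (ii), the relation $\to$ defines a directed graph of maximum out-degree at most $ar$.

\subsection{Defect and its moments}

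\begin{dfn}
A {\em level function} is a map $\ell:V(H)\to\{0,\dots,k\}$ such that $\ell(u)\ge\ell(v)-1$ whenever $v\to u$.
The {\em defect} of $v$ is $\omega(v)=2^{\ell(v)}$, and its {\em weight} is
\[
w(v)=\omega(v)^{a-2/3}=\tau^{\ell(v)}.
\]
For $i\in[a]$ and $j\in[k]$, an {\em $(i,j)$-piece} is the vertex set of a component of the subgraph of $F_i$ induced on $\{v:\ell(v)<j\}$.
\end{dfn}

The key lemma says that every $F_i$ can be cut into light pieces at every scale, while the moment of order $a-2/3$ of the defect stays bounded.
We prove it in Section~\ref{sec:defects}.

\begin{lem} \label{lem:key}
There is a level function such that $w(V(H))\le2n$ and, for all $i\in[a]$ and $j\in[k]$, every $(i,j)$-piece has weight at most $2s_j$.
\end{lem}

The next proposition is the reason that the host pays only for the moment of order $a-1$.

\begin{prop} \label{prop:edge}
For every level function $\ell$ and every edge $e$ of $H$,
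\[
\sum_{i=1}^a\ \sum_{uv\in P_i(e)}\max\{\ell(u),\ell(v)\}\le b+(a-1)\sum_{v\in e}\ell(v),
\]
where the inner sum on the left is over the arcs of $P_i(e)$.
\end{prop}
\begin{proof}
Let $\mu$ be the least level of a vertex of $e$. Every tail of a path $P_i(e)$ has level at most $\mu+1$. An arc between two tails thus
contributes at most $\mu+1$. The last arc of a path ending at $z$ contributes at most $\mu+1+(\ell(z)-\mu)$.
By parts (i) and (iii) of Lemma~\ref{lem:split}, the left side is at most
\[
b(\mu+1)+(a-1)\sum_{z\in e}(\ell(z)-\mu).
\]
The result follows since $b\le r(a-1)$.
\end{proof}

\subsection{Outline of proof}

Partition $[m]$ into $2^{k-j}$ consecutive intervals of length $2^j$, and call them the intervals of level $j$.
A {\em box of level $j$} is a product of $a$ intervals of level $j$. The whole grid $[m]^a$ is the only box of level $k$.
Boxes of level $0$ are called {\em cells}. Two boxes, possibly of different levels, are {\em $i$-aligned} if their projections to the $i$-th
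coordinate intersect.

Here is the idea for graphs. Suppose that we could put about $L$ vertices of $H$ in each cell so that the ends of every arc of $F_i$ agree
in coordinate $i$. Adjacent vertices would then agree in $b$ coordinates. Only an $O(m^{-b})=O(n^{-1/d})$ fraction of all pairs of cells do so,
which is the density we want. This plan fails because a component of $F_i$ may be too large to fit in one slice of the grid.

We therefore place a vertex $v$ in a box of side $\omega(v)$, and ask only for alignment. Such a vertex lets the pieces adjacent to it move
apart at all smaller scales. It also needs a host vertex whose degree is larger than usual by a factor of at most about $\omega(v)^{a-1}$.
Three exponents now have to be compared, namely
\[
a-1<a-\tfrac23<a-\tfrac13.
\]
At most $2n\cdot2^{-(a-2/3)j}$ vertices have level $j$, so the extra degrees have a convergent sum over $j$. The pieces at scale $j$ have
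weight $O(2^{(a-1/3)j})$, while a box of level $j$ has $2^{aj}$ cells, so the relative errors made in distributing the pieces have a convergent sum too.
The gap between the last two exponents is what makes Lemma~\ref{lem:key} possible.

\section{Embedding scheme} \label{sec:embedding}

Fix a level function $\ell$ given by Lemma~\ref{lem:key}.

\begin{thm} \label{thm:place}
One can assign to each $v\in V(H)$ a box $B(v)$ of level $\ell(v)$ so that:
\begin{itemize}
\item[(i)] if $uv$ is an arc of $F_i$, then $B(u)$ and $B(v)$ are $i$-aligned;
\item[(ii)] for $j\ge1$, each box of level $j$ is assigned to at most $3L\cdot2^{2j/3}$ vertices;
\item[(iii)] each cell is assigned to at least $(1-2\eps)L$ and at most $(1+\eps)L$ vertices.
\end{itemize}
\end{thm}
\begin{proof}
For each vertex $v$ we construct nested boxes
\[
[m]^a=B_k(v)\supset B_{k-1}(v)\supset\dots\supset B_{\ell(v)}(v)=B(v),
\]
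where $B_j(v)$ has level $j$. We maintain the following property.
\begin{itemize}
\item[($*$)] If $uv$ is an arc of $F_i$ and $\ell(u),\ell(v)\le j$, then $B_j(u)$ and $B_j(v)$ have the same projection to coordinate $i$.
\end{itemize}
Taking $j=\max\{\ell(u),\ell(v)\}$ in ($*$) gives (i).

Suppose that the boxes $B_j(v)$ have been chosen, where $j\ge1$. Call the vertices of level less than $j$ {\em active}.
We pass to $B_{j-1}(v)$ in $a$ steps. In step $i$, each $(i,j)$-piece chooses a sign. According to this sign, all its vertices keep
the lower half, or all keep the upper half, of their current interval in coordinate $i$.
Whatever the signs are, ($*$) is preserved, because the ends of an arc of $F_i$ between active vertices lie in the same piece.

To choose the signs, note that before step $i$ every active vertex is assigned to a {\em region}. This is a product of $i-1$ intervals of level $j-1$
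and $a-i+1$ intervals of level $j$. Associate with each $(i,j)$-piece $P$ a vector having two entries for each region: the number of vertices
of $P$ assigned to that region, and their total weight. Since all weights are at least $1$, this vector has $\ell_1$-norm at most $2w(P)\le4s_j$.
Take the signs given by Theorem~\ref{thm:BF}. Then each half of each region receives half of its active vertices and half of their weight,
in both cases up to an error of at most $4s_j$.

An error made in one step is halved in each later step. Hence, after $a$ steps, every box $B'$ of level $j-1$ receives a $2^{-a}$ fraction of
the active vertices of the box of level $j$ containing it, and a $2^{-a}$ fraction of their weight, up to errors of at most $8s_j$.

For a box $B$ of level $j$, let $U(B)=\{v:\ell(v)\le j,\ B_j(v)=B\}$, and put
\[
\alpha(B)=\frac{|U(B)|}{L2^{aj}},\qquad\beta(B)=\frac{w(U(B))}{L2^{aj}}.
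\]
The whole grid has $\alpha=1$ and $\beta\le2$. The vertices of $U(B)$ that have level exactly $j$ each have weight $\tau^j$, so there are at most
\begin{equation} \label{eq:stop}
\beta(B)\,L2^{aj}\tau^{-j}=\beta(B)\,L2^{2j/3}
\end{equation}
of them. Put $\delta_j=8s_j/(L2^{a(j-1)})=576\,a2^a2^{-j/3}/L$. For a box $B'\subset B$ of level $j-1$, we have shown that
\[
\beta(B')\le\beta(B)+\delta_j\qquad\text{and}\qquad
\alpha(B)-\beta(B)\tau^{-j}-\delta_j\le\alpha(B')\le\alpha(B)+\delta_j.
\]
Since $\sum_{j\ge1}2^{-j/3}<4$ and $L\ge L_0$, we have $\sum_j\delta_j\le\eps$. Therefore $\beta(B)\le2+\eps\le3$ for every box, and
\eqref{eq:stop} gives (ii). By \eqref{eq:tau}, we also have $\sum_{j\ge1}3\tau^{-j}\le6/\tau\le\eps$.
Thus every cell $B$ satisfies $1-2\eps\le\alpha(B)\le1+\eps$, which is (iii).
\end{proof}

\section{Proof of the main theorem} \label{sec:proof}

\subsection{The host}

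We construct an $r$-graph $G$ on a set $V$ of $n$ vertices. The construction does not depend on $H$.
Each vertex will {\em own} two or three boxes, and the edges will be determined by the boxes.

Let $Q=m^a=n/L$ be the number of cells, and let $X$ be a graph as in Theorem~\ref{thm:expander} whose vertices are the cells.
Partition $V$ into $3Q/2$ classes $V_f$, indexed by the edges $f$ of $X$, with sizes as equal as possible.
Each class has size within $1$ of $2L/3$. Every vertex of $V_f$ owns the two cells that are the ends of $f$.

Next, every box of level $j\ge1$ is given $\lfloor3L\cdot2^{2j/3}\rfloor$ owners. We call these vertices {\em special}, and
take them to be distinct for distinct boxes. The number of special vertices needed is at most
\[
\sum_{j=1}^k2^{a(k-j)}\cdot3L\cdot2^{2j/3}=3n\sum_{j=1}^k\tau^{-j}\le\eps n.
\]
We can therefore choose them so that each class contains at most $2\eps L/3+1$ of them. As $\eps L\ge3$, every edge $f$ of $X$ satisfies
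\begin{equation} \label{eq:class}
|V_f|\le(1+2\eps)\tfrac{2L}3\qquad\text{and}\qquad|\{x\in V_f: x\text{ is not special}\}|\ge(1-2\eps)\tfrac{2L}3.
\end{equation}
A cell has at most $2L+3\le3L$ owners. So for every $j\ge0$, a box of level $j$ has at most $3L\cdot2^{2j/3}$ owners.

\begin{dfn} \label{dfn:admissible}
A tuple $(B_1,\dots,B_r)$ of boxes with levels $\ell_1,\dots,\ell_r$ is {\em admissible} if there are forests $T_1,\dots,T_a$ on $[r]$,
with $b$ edges in total, such that $B_u$ and $B_v$ are $i$-aligned whenever $uv\in T_i$, and
\begin{equation} \label{eq:admissible}
\sum_{i=1}^a\ \sum_{uv\in T_i}\max\{\ell_u,\ell_v\}\le b+(a-1)\sum_{u=1}^r\ell_u.
\end{equation}
\end{dfn}

Distinct vertices $x_1,\dots,x_r$ form an edge of $G$ if there is an admissible tuple $(B_1,\dots,B_r)$ in which $x_u$ owns $B_u$ for every $u$.

\begin{lem} \label{lem:edges}
The $r$-graph $G$ has $O(n^{r-1/d})$ edges.
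\end{lem}
\begin{proof}
Fix levels $\ell_1,\dots,\ell_r$ and forests $T_1,\dots,T_a$ with $b$ edges in total that satisfy \eqref{eq:admissible}. Put $\Lambda=\sum_u\ell_u$.
There are $m^{ar}2^{-a\Lambda}$ tuples of boxes with these levels. Choose one uniformly at random, so that all $ar$ projections are independent.

A given interval of level $\ell_u$ meets exactly a $2^{\max\{\ell_u,\ell_v\}}/m$ fraction of the intervals of level $\ell_v$.
Root each component of each forest, and reveal the projections from the roots outward. The probability that all the required alignments hold is
\[
\prod_{i=1}^a\ \prod_{uv\in T_i}\frac{2^{\max\{\ell_u,\ell_v\}}}m\le m^{-b}\,2^{b+(a-1)\Lambda}.
\]
Hence at most $2^bm^{ar-b}2^{-\Lambda}$ tuples have these alignments. Each gives at most $(3L)^r2^{2\Lambda/3}$ edges.
There are at most $2^{ar^2}$ choices for the forests, and so the number of edges of $G$ is at most
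\[
2^{ar^2+b}(3L)^r\,m^{ar-b}\Big(\sum_{j\ge0}2^{-j/3}\Big)^r.
\]
Since $L=O(1)$ and $m^a\le n$, this is $O(n^{r-b/a})$.
\end{proof}

\subsection{Finding the copy}

\begin{lem} \label{lem:match}
For the boxes $B(v)$ of Theorem~\ref{thm:place}, there is a bijection $\phi:V(H)\to V$ such that $\phi(v)$ owns $B(v)$ for every $v$.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:place}(ii), we can map the vertices of positive level injectively to special vertices that own their boxes.
Call the unused vertices of $V$ {\em free}. Their number equals the number of vertices of $H$ of level $0$.
By \eqref{eq:class}, each class has between $(1-2\eps)2L/3$ and $(1+2\eps)2L/3$ free vertices.

For a set $S$ of cells, let $h(S)$ be the number of vertices $v$ with $B(v)\in S$, and let $g(S)$ be the number of free vertices that own a cell of $S$.
By Hall's theorem, it suffices to prove $g(S)\ge h(S)$ for all $S$. Recall that $c/3=4\eps$ and $\eps\le1/12$.

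If $|S|\le Q/2$, then at least $(3+c)|S|/2$ edges of $X$ have an end in $S$. Using Theorem~\ref{thm:place}(iii), we get
\[
g(S)\ge(1-2\eps)(1+4\eps)L|S|\ge(1+\eps)L|S|\ge h(S).
\]
If $|S|>Q/2$, let $T$ be the complement of $S$. At most $(3-c)|T|/2$ edges of $X$ lie inside $T$.
The number of free vertices that own no cell of $S$ is therefore at most
\[
(1+2\eps)(1-4\eps)L|T|\le(1-2\eps)L|T|\le h(T).
\]
There are $h(S)+h(T)$ free vertices in all, so again $g(S)\ge h(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The host $G$ has $n$ vertices, and has $O(n^{r-1/d})$ edges by Lemma~\ref{lem:edges}. Given $H$, let $\phi$ be the bijection of Lemma~\ref{lem:match}.
Consider an edge $e=\{v_1,\dots,v_r\}$ of $H$. Regard $P_1(e),\dots,P_a(e)$ as forests on $[r]$.
They have $b$ edges in total by Lemma~\ref{lem:split}(i). Theorem~\ref{thm:place}(i) gives the alignments required in Definition~\ref{dfn:admissible},
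and Proposition~\ref{prop:edge} gives \eqref{eq:admissible}. So $(B(v_1),\dots,B(v_r))$ is admissible, and $\phi(e)$ is an edge of $G$.
\end{proof}

\section{Choosing the defects} \label{sec:defects}

It remains to prove Lemma~\ref{lem:key}. Raising the level of a vertex cuts some pieces, but it also makes other pieces heavier,
at other scales and in other coordinates. We handle these effects together by minimizing a potential. We first record how a piece is cut.

\begin{lem} \label{lem:cut}
Let $F$ be a connected graph with at most one cycle and with positive vertex weights of total $x$. There is a set $S$ of at most two vertices such
that every component of $F-S$ has weight at most $x/2$.
\end{lem}
\begin{proof}
Delete a vertex of the cycle, if there is one. At most one tree of the remaining forest has weight more than $x/2$.
In that tree, start at any vertex and, as long as the deletion of the current vertex would leave a component of weight more than $x/2$,
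step into that component. The walk never reverses an edge, so it stops. Delete the vertex at which it stops.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Put $\lambda_j=2^{-j/6}/(9a)$. Since $\sum_{j\ge1}2^{-j/6}<9$, we have
\begin{equation} \label{eq:lambda}
a\sum_{j=1}^k\lambda_j\le1\qquad\text{and}\qquad\lambda_js_j=8\cdot2^{j/6}\tau^j.
\end{equation}
For a level function $\ell$ with weights $w$, define
\[
\Psi(\ell)=w(V(H))+\sum_{i=1}^a\sum_{j=1}^k\lambda_j\sum_{P}\big(w(P)-s_j\big)_+,
\]
where $P$ runs over the $(i,j)$-pieces. For fixed $i$ and $j$ the pieces are disjoint, so the zero function has $\Psi\le2n$.
Let $\ell$ be a level function that minimizes $\Psi$. Then $w(V(H))\le\Psi(\ell)\le2n$.

Suppose that some $(i,j)$-piece $P$ has weight $x>2s_j$. Let $S\subseteq P$ be the set given by Lemma~\ref{lem:cut} for the subgraph of $F_i$ induced on $P$.
Let $\rho(u)$ be the length of a shortest directed path from $S$ to $u$ under the relation $\to$, with $\rho(u)=\infty$ if there is none. Define
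\[
\ell'(u)=\max\{\ell(u),\,j-\rho(u)\}.
\]
If $v\to u$, then $\rho(u)\le\rho(v)+1$, so $\ell'$ is a level function. At most $2(ar)^h$ vertices have $\rho(u)=h$.
By \eqref{eq:tau}, passing from $\ell$ to $\ell'$ increases the total weight by at most
\begin{equation} \label{eq:increase}
\sum_{h=0}^j2(ar)^h\tau^{j-h}\le4\tau^j.
\end{equation}

We compare $\Psi(\ell')$ with $\Psi(\ell)$ by changing first the pieces and then the weights. As $\ell'\ge\ell$, for all $i'$ and $j'$ every
new $(i',j')$-piece lies inside an old $(i',j')$-piece. For nonnegative numbers $x_h$ and $s$ we have
\[
\sum_h(x_h-s)_+\le\Big(\sum_hx_h-s\Big)_+.
\]
Thus, with the old weights, no old piece contributes less to $\Psi$ than the new pieces inside it do together.

For $P$ we gain more. The vertices of $S$ now have level at least $j$, so the new $(i,j)$-pieces inside $P$ have old weights $x_h\le x/2$. It follows that
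\[
\sum_h(x_h-s_j)_+\le x-2s_j.
\]
Indeed, if no $x_h$ exceeds $s_j$, then the sum is $0$. If exactly one does, then the sum is at most $x/2-s_j\le x-2s_j$. If at least two do,
then $s_j$ is subtracted at least twice. Since $P$ had the term $x-s_j$, changing the pieces lowers $\Psi$ by at least $\lambda_js_j$.

Now change the weights. Each vertex lies in at most one $(i',j')$-piece for each $i'$ and $j'$. By \eqref{eq:lambda} and \eqref{eq:increase},
this raises $\Psi$ by at most $2\cdot4\tau^j$. Altogether,
\[
\Psi(\ell')-\Psi(\ell)\le8\tau^j-8\cdot2^{j/6}\tau^j<0,
\]
contrary to the choice of $\ell$.
\end{proof}

\section{Concluding remarks} \label{sec:remarks}

\noindent \textbf{Finding the embedding}.
The improving step in Section~\ref{sec:defects} lowers $\Psi$ by at least $1$. Starting from the zero function, it produces a suitable level function after
at most $2n$ steps. The other parts of the proof use bipartite matchings, bipartite edge colorings and the Beck--Fiala theorem, all of which are constructive.
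So, for fixed $r$ and $d$ and given the host, a copy of $H$ can be found in deterministic polynomial time.

\medskip

\noindent \textbf{Irrational densities}.
Our constant depends on the integers $a$ and $b$. For irrational $d>\frac1{r-1}$, approximating $d$ from both sides shows that the least number of edges
is $n^{r-1/d+o(1)}$. We do not know whether $O(n^{r-1/d})$ edges suffice in this case.

\medskip

\noindent \textbf{Degrees in the host}.
The owners of large boxes have very large degree. Some such vertices are unavoidable in Theorems~\ref{thm:main} and \ref{thm:degenerate},
since these families contain large stars. For Theorem~\ref{thm:bounded} there is no such obstruction, and it would be interesting to know whether
a host on exactly $n$ vertices can have maximum degree $O(n^{r-1-r/\Delta})$.

\end{document}
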